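\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,titlesec,hyperref}
\numberwithin{equation}{section}
\titleformat{\section}{\normalfont\normalsize\centering}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathbf m}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bla}{\boldsymbol\lambda}

\title{\textbf{ONE-LEVEL DENSITY OF ZEROS OF $\GL(n)$ $L$-FUNCTIONS OF PRIME LEVEL}}
\author{Claude}
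\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming GRH, we prove the Katz--Sarnak prediction for the harmonic one-level density of $\GL(3)$ newforms of prime level $q$, for test functions with Fourier support in $(-4,4)$. This is a unitary family of size about $q^2$, so the primes involved reach the square of the size of the family. More generally, for every $n\ge3$ and every individual even nebentypus, we obtain the support $(-n-1,n+1)$ on $\GL(n)$. It follows that a harmonic proportion of at least $n/(n+1)$ of the central values are non-zero. The proof transfers the off-diagonal terms of the Kuznetsov formula to a smaller family on $\GL(n-1)$, and uses no bounds for Kloosterman sums or Bessel functions.
\end{abstract}

\section{INTRODUCTION}

\subsection{Background and main result}
Consider a family of $L$-functions of conductor $q$ with unitary symmetry, and write their zeros as $\frac12+i\gamma$. The density conjecture of Katz and Sarnak \cite{KS} predicts that the average of
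\[
\sum_\gamma\varphi\Big(\frac{\gamma\log q}{2\pi}\Big)
\]
over the family tends to $\int\varphi$. If $\widehat\varphi(u)=\int\varphi(x)e(-xu)\,dx$ is supported in $(-\delta,\delta)$, this is a statement about primes up to $q^\delta$. The problem is to make $\delta$ large.

Under GRH, Iwaniec, Luo and Sarnak \cite{ILS} obtained $\delta=2$ for holomorphic newforms of level $q$, a family of size about $q$. Three later results concern families whose size is the square of the conductor. Drappeau, Pratt and Radziwi\l\l\ \cite{DPR} reached $\delta=2+\frac{50}{1093}$ unconditionally for Dirichlet characters of varying modulus. Under GRH, Baluyot, Chandee and Li \cite{BCL} reached $\delta=4$ for newforms of varying level, and Paul \cite{P} reached $\delta=\frac83$ for forms on $\Gamma_1(q)$.

In \cite{ILS} and \cite{BCL} the primes go up to the square of the size of the family. This is a natural barrier: past it, a single $L$-function with a zero near $s=1$ would be visible in the average. Both of these families are orthogonal, while the unitary families of \cite{DPR} and \cite{P} stop well short of the barrier. Paul asked whether the attainable support is governed by the symmetry group or by finer structure. We show that a unitary family of the same size does reach $\delta=4$, at a single prime level. This is the first case of a theorem valid in every degree $n\ge3$.

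Earlier density theorems in higher rank have small support. See Goldfeld and Kontorovich \cite{GK} for $\GL(3)$, and Matz and Templier \cite{MT} and Jana \cite{J} for $\GL(n)$.

Fix $n\ge3$. Let $\HH=\GL_n(\R)/\mathrm O(n)\R^\times$, let $U$ be the group of upper triangular unipotent matrices, and put $\psi(u)=e(u_{12}+\dots+u_{n-1,n})$. For a prime $q$ let
\[
\Gamma=\Gamma_0(q)=\{\gamma\in\GL_n(\Z):\ \gamma_{n1}\equiv\dots\equiv\gamma_{n,n-1}\equiv0\ (\mathrm{mod}\ q)\}.
\]
Let $\chi$ be an even character modulo $q$, possibly trivial. Write $\F=\F_n(q,\chi)$ for the set of Hecke--Maass cuspidal newforms $f$ on $\HH$ of conductor $q$ with $f(\gamma g)=\chi(\gamma_{nn})f(g)$ for $\gamma\in\Gamma$. We take one form from each representation, with $\int_{\Gamma\backslash\HH}|f|^2=1$. A fixed, large enough spectral window contains about $q^{n-1}$ of them.

Fix any smooth function $W$ on $\HH$, compactly supported modulo $U(\R)$, with
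\[
W(ug)=\psi(u)W(g),\qquad \int_{U(\Z)\backslash\HH}|W|^2=1.
\]
The harmonic average is
\[
\sumh_{f\in\F}\alpha_f=\sum_{f\in\F}\Big|\int_{U(\Z)\backslash\HH}f\,\overline W\Big|^2\alpha_f .
\]
These are the usual weights of the Kuznetsov formula, as in \cite{B}: the squared modulus of the first Fourier coefficient, times a rapidly decreasing function of the spectral parameter. Their total mass tends to $1$ by Lemma \ref{small}. Throughout, GRH means the Riemann hypothesis for standard $L$-functions of cuspidal representations of $\GL(k)$ over $\Q$ with $k\le n$. We do not assume the Ramanujan conjecture.

\begin{theorem}\label{main}
Assume GRH. Let $n\ge3$, and let $\varphi$ be an even Schwartz function with $\operatorname{supp}\widehat\varphi\subset(-n-1,n+1)$. For $q$ prime, uniformly in even $\chi \bmod q$,
\[
\sumh_{f\in\F_n(q,\chi)}\ \sum_{\gamma_f}\varphi\Big(\frac{\gamma_f\log q}{2\pi}\Big)=\int_{-\infty}^\infty\varphi(x)\,dx+O\Big(\frac1{\log q}\Big).
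\]
In particular, the support $(-4,4)$ is admissible on $\GL(3)$.
\end{theorem}

Averaging over $\chi$ gives the same statement for $\Gamma_1(q)\subset\GL_n(\Z)$. The proof needs $n\ge3$, and we claim nothing new for $n=2$.

\subsection{Application}
For holomorphic forms on $\Gamma_1(q)$, Paul deduced from GRH that $62.5\%$ of the central values are non-zero, and Zhou \cite{Z} obtained $50\%$ unconditionally. Theorem \ref{main} gives $75\%$ on $\GL(3)$, and a proportion tending to $100\%$ with the degree.

\begin{corollary}
Assume GRH. For $n\ge3$, uniformly in $\chi$,
\[
\liminf_{q\to\infty}\ \sumh_{f\in\F_n(q,\chi)}\mathbf 1_{L(\frac12,f)\ne0}\ \ge\ \frac n{n+1}.
\]
\end{corollary}

\begin{proof}
Take $\varphi=g^2$, where $\widehat g$ is real, even, smooth and compactly supported in $(-\frac{n+1}2,\frac{n+1}2)$. Since $\varphi\ge0$, the average order of vanishing at $\frac12$ is at most $\varphi(0)^{-1}\int\varphi+o(1)$. As $\widehat g$ approaches the indicator function of the interval, this ratio tends to $1/(n+1)$.
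\end{proof}

\subsection{Outline of the proof}
The average of a Dirichlet polynomial of length $R^n$ is an inner product of two Poincar\'e series. Unfolding one of them gives a sum over the last rows
\[
v=(qt_1,\dots,qt_{n-1},v_n),\qquad |v|\ll R,
\]
of matrices in $\Gamma$. When $R$ is a little smaller than $q$ only the diagonal survives. The archimedean form of this observation is \cite[Theorem 1]{J}. Our task is to go further.

Suppose that $v_1=c=qt\ne0$. Then the relevant points lie near translates of $\GL_{n-1}(\R)$ by rational vectors with denominator $c$. On these translates the Poincar\'e series is an automorphic function on $\GL(n-1)$ of level $c$, and GRH bounds its mean square. For $n=2$ this is the expansion into Dirichlet characters in \cite{ILS}. Passing to a smaller family before using GRH is also the strategy of \cite{BCL}, and expanding along a subgroup is familiar from \cite{MV}.

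For $n\ge3$ there is a further saving. The character $\psi$ does not see the entry $u_{1n}$. Averaging over that entry fixes the nebentypus at $q$ of the forms on $\GL(n-1)$, which saves $q^{1/2}$. The total is
\[
q^{-1/2+\epsilon}(R/q)^{n/2}=q^\epsilon\big(R^n/q^{n+1}\big)^{1/2}.
\]
The rows $(0,\dots,0,c,v_n)$ do not allow this averaging. For them we descend to $\GL(1)$.

Sums over primes are large on some Eisenstein series, because of the pole of $\zeta$. We avoid this by writing $L'/L=(1/L)\cdot L'$. The functional equation shortens the second factor to length $q^{1+\epsilon}$, where a large sieve applies. The off-diagonal estimates then use GRH only for $1/L$.

\section{PRELIMINARY LEMMAS}

Put $r=n-1$ and let $q$ be large. Implied constants may depend on $n$, $W$, $\varphi$ and $\epsilon$, and the small number $\epsilon>0$ may change from line to line. Fix a real $V\in C_c^\infty([\frac12,2])$ with $\sum_{j\ge0}V(x/2^j)=1$ for $x\ge1$.

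\subsection{$L$-functions}
Let $\sigma$ be an isobaric sum of unitary cuspidal representations, of degree at most $n$. Let $\lambda_\sigma$ and $\mu_\sigma$ be the coefficients of $L(s,\sigma)$ and $1/L(s,\sigma)$. Let $C(\sigma)$ be $2$ plus the largest modulus of an archimedean parameter. By \cite{LRS,MS}, with $\vartheta=1/(n^2+1)$, the local parameters at every prime satisfy
\begin{equation}\label{lrs}
|\alpha_j(p)|\le p^{1/2-\vartheta},
\end{equation}
and the analogous bound holds at infinity.

\begin{lemma}\label{grh}
Assume GRH. If the conductor of $\sigma$ divides $\ell$, then for $D>0$ and $\tau\in\R$,
\[
\sum_{(d,\ell)=1}\mu_\sigma(d)\,d^{-1/2+i\tau}V(d/D)\ll\big(\ell\,C(\sigma)(1+|\tau|)(1+D)\big)^\epsilon .
\]
\end{lemma}

\begin{proof}
Littlewood's argument \cite[Theorem 14.2]{T} uses only GRH, the convexity bound and absolute convergence on $\Re s=2$. It gives $|L(s,\sigma)|^{\pm1}\ll(\ell\,C(\sigma)|s|)^\epsilon$ on $\Re s=\frac12+\epsilon$. By \eqref{lrs}, removing the Euler factors at $p\mid\ell$ costs $\ell^\epsilon$. Apply Mellin inversion and move the contour to this line, crossing no pole.
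\end{proof}

\subsection{The Hecke algebra}
For $1\le k\le n$ let $\mathcal H_k$ be the tensor product, over primes $p\ne q$, of the rings of symmetric polynomials in $x_{p,1},\dots,x_{p,k}$. It has a basis $[\m]$ indexed by $\m\in\N^k$ with entries prime to $q$. The $p$-component of $[\m]$ is the Schur polynomial of the partition with parts $\operatorname{ord}_p(m_j\cdots m_k)$. The algebra is graded multiplicatively by $|\m|=\prod m_j^j$.

For $b=\sum b(\m)[\m]$ we put $\|b\|^2=\sum|b(\m)|^2$, and $\bar b$ has the conjugate coefficients. The value of $b$ at the Satake parameters of $\sigma$ is $b(\sigma)$. Let $\bla(m)=[m,1,\dots,1]$. Let $\bmu$ be multiplicative, with $\bmu(p^j)$ equal to $(-1)^j$ times the $j$-th elementary symmetric polynomial. These elements take the values $\lambda_\sigma(m)$ and $\mu_\sigma(d)$.

For $b\in\mathcal H_n$ and $\mathbf z\in\N^{n-k}$, define the slice $b_{\mathbf z}\in\mathcal H_k$ by $b_{\mathbf z}(\m)=b(\m,\mathbf z)$. The map $b\mapsto b_{\mathbf 1}$ sets the last $n-k$ variables equal to zero, so it is a ring homomorphism. Working prime by prime, we get
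\begin{equation}\label{slice}
(b'b)_{\mathbf z}=b'_{\mathbf 1}\,b_{\mathbf z}\qquad\text{if $b'$ involves no prime dividing an entry of $\mathbf z$.}
\end{equation}
To evaluate $b\in\mathcal H_r$ on a representation of $\GL(n)$, we replace each $[\m]$ by $[\m,1]$.

\subsection{Poincar\'e series}
Embed $\GL_r$ in the upper left corner of $\GL_n$. For a column $\xi\in\R^r$ put $u(\xi)=\left(\begin{smallmatrix}I&\xi\\0&1\end{smallmatrix}\right)$. Every point of $\HH$ has the form $u(\xi)h$ with $h\in\GL_r(\R)$. The invariant measure is $d\xi\,dh/|\det h|$, where $dh$ is a Haar measure. Let $\Gamma_\infty\subset\Gamma$ consist of the matrices with last row $(0,\dots,0,1)$. For $\m\in\N^r$ put
\[
y_\m=\operatorname{diag}(m_1\cdots m_r,\ m_2\cdots m_r,\ \dots,\ m_r,\ 1),\qquad \rho(\m)=\prod_jm_j^{j(n-j)/2}.
\]
For any finitely supported $b$ on $\N^r$ define
\[
\Phi_b(g)=\sum_\m\frac{b(\m)}{\rho(\m)}\sum_{\gamma\in U(\Z)\backslash\Gamma_\infty}W(y_\m\gamma g),
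\qquad
F_b(g)=\sum_{\gamma\in\pm\Gamma_\infty\backslash\Gamma}\bar\chi(\gamma_{nn})\Phi_b(\gamma g).
\]
The function $F_b$ is smooth and compactly supported modulo $\Gamma$. We write $F=F_{[\mathbf 1]}$.

The series $\Phi_b$ is a Fourier--Whittaker expansion. Integrating over the columns of $U$ from last to first shows that its coefficient at the character $\psi(y_\m uy_\m^{-1})$ is the single term $b(\m)\rho(\m)^{-1}W(y_\m g)$. Hence unfolding gives
\begin{equation}\label{unfold}
\int_{\Gamma_\infty\backslash\HH}\Phi_b\overline{\Phi_{b'}}=\sum_\m b(\m)\overline{b'(\m)}.
\end{equation}

Suppose $W(y_\m g)\ne0$, and write $g=u\operatorname{diag}(y_1,\dots,y_n)k$ with $y_j>0$ and $k\in\mathrm O(n)$. Then $y_n$ is the length of the last row of $g$, and
\begin{equation}\label{supp}
y_j\asymp\frac{y_n}{m_j\cdots m_r},\qquad y_n^n\asymp|\m|\,|\det g|.
\end{equation}
Reducing $u$ modulo $U(\Z)$, we see that the lattice $\Z^ng$ is generated by vectors of length $O(y_n)$.

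\begin{lemma}\label{count}
Let $\mathcal L$ be a lattice of rank at most $n$ and covolume $\gg1/N$, generated by vectors of length $O(1)$. Let $S\subset\mathcal L$ consist of vectors of length $O(1)$ whose images in $\mathcal L/q\mathcal L$ lie on a line. Then either $S$ lies on a line through the origin, or $|S|\ll N/q$.
\end{lemma}

\begin{proof}
Suppose $S$ generates a lattice $\mathcal L_0$ of rank $j\ge2$. Its covering radius is $O(1)$, so $|S|\ll1/\operatorname{covol}\mathcal L_0$. Let $\mathcal L_1=\mathcal L\cap\R\mathcal L_0$. The quotient $\mathcal L/\mathcal L_1$ has covolume $O(1)$, so $\operatorname{covol}\mathcal L_1\gg1/N$. Since $\mathcal L_1/q\mathcal L_1$ embeds in $\mathcal L/q\mathcal L$, we have $[\mathcal L_1:\mathcal L_0]\ge q^{j-1}\ge q$.
\end{proof}

Now decompose $F_b$ spectrally. By unfolding, only generic representations occur. By \cite{MW} these are isobaric sums $\pi$ of unitary cuspidal representations. They are spherical at infinity, their conductor divides $q$ \cite{JPSS}, and they share one central character $\omega$, determined by $\chi$. If $E$ is a cusp form or Eisenstein series in $\pi$, Shintani's formula \cite{S} gives $\langle E,F_{\bar b}\rangle=b(\pi)\langle E,F\rangle$ for $b\in\mathcal H_r$. So the spectral measure $\nu$ of $F$ satisfies
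\begin{equation}\label{kuz}
\int b(\pi)\overline{b'(\pi)}\,d\nu(\pi)=\langle F_{\bar b'},F_{\bar b}\rangle\qquad(b,b'\in\mathcal H_r).
\end{equation}
The restriction of $\nu$ to $\F$ is our harmonic average. For large $q$ the total mass $\|F\|^2$ is $1$. Indeed, after unfolding, \eqref{supp} allows only last rows of bounded length, and \eqref{unfold} applies.

The next lemma is a form of the large sieve in \cite[Theorem 4]{B}. Bounding Poincar\'e series by counting is also the method of \cite{ABN}.

\begin{lemma}\label{sieve}
If $b\in\mathcal H_r$ is supported on $|\m|\le N$, then
\[
\int|b(\pi)|^2d\nu\ll(1+N/q)\|b\|^2.
\]
Moreover $\int C(\pi)^Ad\nu\ll_A1$ for every $A$.
\end{lemma}

\begin{proof}
Scale $g$ so that $|\det g|=1/N$. The terms of $F_b(g)$ are indexed by primitive rows $v$ lying on one line modulo $q$. By \eqref{supp} and Lemma \ref{count} for $\Z^ng$, only $O(1+N/q)$ of them are non-zero. Cauchy--Schwarz and \eqref{unfold} give the first claim. For the second, take $b=[\mathbf 1]$ and replace $W$ by its images under powers of the Laplacian.
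\end{proof}

\begin{lemma}\label{small}
The representations outside $\F$ have $\nu$-measure $O(q^{-1/(3n)})$.
\end{lemma}

\begin{proof}
Since $q$ is prime, each such $\pi$ has a cuspidal constituent $\pi_0|\det|^{it}$ that is unramified at all places, where $\pi_0$ has trivial central character. By Lemma \ref{sieve} we may assume $C(\pi)\le q^\epsilon$. Then $t\ll q^\epsilon$, and by Donnelly's upper bound in the Weyl law \cite{D} there are $q^{O(\epsilon)}$ choices of $\pi_0$.

Fix $\pi_0$ and a Satake parameter $\alpha_p$ of $\pi_0$ at each $p\le x=q^{1/(2n)}$. Put $\beta=\alpha_pp^{-it}$ and consider
\[
Q_p=\prod_{j=1}^n\frac{x_{p,j}-\beta}{1+|\beta|}
\]
as a class function on the coset $\{\det=\omega(p)\}$ of $\mathrm{SU}(n)$ in $\mathrm U(n)$. The Schur polynomials with fewer than $n$ parts are orthonormal there. We have $\|Q_p\|\asymp1$: consider the coefficient of $\sum_j x_{p,j}$ if $\frac12\le|\beta|\le2$, and the constant coefficient otherwise.

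The function $1-|Q_p|^2/\|Q_p\|^2$ has mean zero. Writing $\bar x_{p,j}=x_{p,j}^{-1}$, we can therefore express it as a combination $Z_{p,t}$ of the $[\m]$ with $|\m|\in\{p,\dots,p^{2n}\}$. Its coefficients and their $t$-derivatives are $O(\log p)$. Also $Z_{p,t}(\pi)=1$ whenever $\beta$ is a Satake parameter of $\pi$.

Let $Z_t$ be the mean of $Z_{p,t}$ over $p\le x$. By Sobolev's inequality and Lemma \ref{sieve}, the $\pi$ attached to $\pi_0$ have measure
\[
\ll\int_{|t|\ll q^\epsilon}\int\big(|Z_t(\pi)|^2+|\partial_tZ_t(\pi)|^2\big)\,d\nu\,dt\ll q^\epsilon x^{-1}.
\]
Summing over $\pi_0$ completes the proof.
\end{proof}

\section{PROOF OF THEOREM \ref{main}}

\subsection{Initial setup}
We may assume that $\varphi$ is real and that $\widehat\varphi$ is supported in $[-\delta,\delta]$ with $\delta<n+1$. By the explicit formula \cite[Proposition 2.1]{RS},
\[
\sum_{\gamma_f}\varphi\Big(\frac{\gamma_f\log q}{2\pi}\Big)=\int\varphi-\frac{2\,\Re S(f)}{\log q}+O\Big(\frac{\log C(f)}{\log q}\Big),
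\]
where
\[
S(f)=\sum_{(dm,q)=1}\frac{\mu_f(d)\lambda_f(m)\log m}{\sqrt{dm}}\ \widehat\varphi\Big(\frac{\log dm}{\log q}\Big).
\]
Here we removed the powers of $q$ using \eqref{lrs}. By Lemmas \ref{sieve} and \ref{small}, it suffices to show that the harmonic average of $S(f)$ is $O(1)$.

Insert dyadic partitions in $d$ and $m$, and then the integral defining $\widehat\varphi$. This gives
\begin{equation}\label{dyadic}
S(f)=\int\varphi(x)\sum_{DN\le4q^\delta}M(f)B(f)\,dx,
\end{equation}
where $D,N\ge1$ are powers of $2$, $\tau=-2\pi x/\log q$, and $M,B\in\mathcal H_n$ are
\[
M=\sum_{q\nmid d}\bmu(d)\,d^{-1/2+i\tau}V\Big(\frac dD\Big),\qquad
B=\sum_{q\nmid m}\bla(m)\,m^{-1/2+i\tau}\log m\ V\Big(\frac mN\Big).
\]
Since $\varphi$ decays rapidly, implied constants may from now on depend polynomially on $\tau$. By Lemma \ref{grh}, $M(\pi)\ll(qC(\pi))^\epsilon$ on the whole support of $\nu$.

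Suppose first that $N>q^{1+\epsilon}$. Write $B(f)$ as a Mellin integral of
\[
L(s,f)+L(s,f)\big(L_q(s,f)^{-1}-1\big),
\]
where $L_q$ is the Euler factor at $q$. For the first term, move the contour far to the left and use the functional equation. For the second, use the line $\Re s=\frac12+\epsilon$, Littlewood's bound and \eqref{lrs}. We get $B(f)\ll q^{-\vartheta+\epsilon}C(f)^{O(1)}$. So these $N$ contribute a negative power of $q$ on average.

From now on $N\le q^{1+\epsilon}$. By H\"older's inequality and Lemmas \ref{sieve} and \ref{small},
\begin{equation}\label{complete}
\sumh_{f\in\F}M(f)B(f)=\int M(\pi)B(\pi)\,d\nu+O\big(q^{-1/(12n)+\epsilon}\big).
\end{equation}
Put $X=DN$ and $b=\overline{MB}$. Conjugation only changes the sign of $\tau$, so in the estimates below we rename $\tau$ and write $b=MB$. Since $[\m,z](\pi)=\omega(z)[\m,1](\pi)$, formula \eqref{kuz} bounds the integral in \eqref{complete} by
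\begin{equation}\label{centre}
\sum_z|\langle F_{b_z},F\rangle|.
\end{equation}
The slice $b_z\in\mathcal H_r$ is supported on $|\m|\asymp R^n$, where $R=X^{1/n}/z$.

We shall need to separate the part of $M$ that involves a given set of primes.

\begin{lemma}\label{factor}
Let $1\le k<n$ and $\mathbf z\in\N^{n-k}$. Let $\ell\le q^{O(1)}$ be divisible by $q$ and by the entries of $\mathbf z$. Then in $\mathcal H_k$ we have
\[
b_{\mathbf z}=\sum_{d\mid\ell^n,\ q\nmid d}d^{-1/2}M_dB_d,\qquad
M_d=d^{i\tau}\sum_{(d',\ell)=1}\bmu(d')\,d'^{-1/2+i\tau}V\Big(\frac{dd'}D\Big).
\]
Here $\|B_d\|\ll q^\epsilon$, and $B_d$ is supported on those $\m$ with $|\m|\le2dN$ and $m_j\mid d$ for all $j\ge2$.
\end{lemma}

\begin{proof}
Apply \eqref{slice}, with $B_d=(\bmu(d)B)_{\mathbf z}$. By Pieri's rule, $\pm\bmu(p^j)\bla(p^a)$ is a sum of at most two distinct Schur polynomials of hook shape and degree $a+j$. This gives the support and the norm bound.
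\end{proof}

Now unfold $F$. Choose a bounded set $\mathcal C\subset\HH$ that represents the support of $W$ modulo $U(\Z)$ and has the form $\{u(\xi)h:\xi\in[0,1)^r,\ h\in\mathcal C'\}$. We represent its points by upper triangular matrices of determinant $1$. For $1\le i\le r$ and $t\ge1$, put $c=qt$ and
\[
\mathcal V_i(t)=\{v\in\Z^n\text{ primitive}:\ v_1=\dots=v_{i-1}=0,\ v_i=c,\ q\mid v_j\text{ for }j<n\}.
\]
Let $\gamma_v\in\Gamma$ have last row $v$. By \eqref{unfold},
\begin{equation}\label{geom}
\langle F_{b_z},F\rangle=b(\mathbf 1,z)+\sum_{i=1}^{r}\sum_{t\ge1}I_i(t),
\end{equation}
where
\[
I_i(t)=\int_{\mathcal C}\overline{W(g)}\sum_{v\in\mathcal V_i(t)}\bar\chi(v_n)\Phi_{b_z}(\gamma_vg)\,dg .
\]
By \eqref{supp}, only $|v|\ll R$ contribute. So we may assume $t\ll R/q\ll q^{1/n}$. In particular $q\nmid t$, and
\[
Y:=R/c\gg1.
\]
The next two lemmas are proved in Sections \ref{generic} and \ref{last}.

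\begin{lemma}\label{A}
Assume GRH. For $i\le n-2$ we have $I_i(t)\ll q^{-1/2+\epsilon}(R/q)^{(n-2)/2}$.
\end{lemma}

\begin{lemma}\label{B}
Assume GRH. We have $I_{n-1}(t)\ll q^{-1/2+\epsilon}(R/q)^{1/2}$.
\end{lemma}

Both proofs use the following inequality. If $H\ge0$ is a function on $\Gamma_\infty\backslash\HH$, then
\begin{equation}\label{fold}
\int_{\mathcal C}\sum_{v\in\mathcal V_i(t)}H(\gamma_vg)\,dg\ll\int_{\Gamma_\infty\backslash\HH}H .
\end{equation}
To see this, extend the sum to all of $\Gamma_\infty\backslash\GL_n(\Z)$, and note that $\mathcal C$ maps to $\GL_n(\Z)\backslash\HH$ with bounded multiplicity.

\subsection{Proof of Theorem \ref{main}}
The coefficient $b(\mathbf 1,z)$ vanishes unless $z^n\asymp X$, and by Pieri's rule it is $O(X^{-1/2+\epsilon})$. Since $n\ge3$, the diagonal terms contribute $O(X^{-1/7})$ to \eqref{centre}. By Lemmas \ref{A} and \ref{B}, the other terms of \eqref{geom} contribute
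\[
\ll q^{-1/2+\epsilon}\sum_z\Big(\frac{X^{1/n}}{zq}\Big)^{n/2}\ll q^\epsilon\Big(\frac X{q^{n+1}}\Big)^{1/2}\ll q^{(\delta-n-1)/2+\epsilon}.
\]
This is a negative power of $q$. The sum of $(DN)^{-1/7}$ over powers of $2$ converges. Hence \eqref{dyadic} and \eqref{complete} show that the harmonic average of $S(f)$ is $O(1)$, as required. \qed

\section{PROOF OF LEMMA \ref{A} -- DESCENT TO $\GL(n-1)$}\label{generic}

Write $\Phi=\Phi_{b_z}$ and $\mathcal V=\mathcal V_i(t)$.

\subsection{An extra average}
Let $\mathcal S$ be the group of units $s$ modulo $c$ with $s\equiv1\pmod t$. It has order $q-1$. For a primitive column $x=\binom ac\in\Z^n$, with $a\in\Z^r$, put
\[
\Phi^x(g)=\frac1{q-1}\sum_{s\in\mathcal S}\chi(s)\,\Phi\Big(u\Big(\frac{(s-1)a}c\Big)g\Big).
\]
Since $\Phi$ is $\Gamma_\infty$-invariant, we have $\Phi^{\gamma x}(\gamma g)=\Phi^x(g)$ for $\gamma\in\Gamma_\infty$. Let $x(v)=\binom ac$ be the $i$-th column of $\gamma_v$. We claim that
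\begin{equation}\label{avg}
I_i(t)=\int_{\mathcal C}\overline{W(g)}\sum_{v\in\mathcal V}\bar\chi(v_n)\Phi^{x(v)}(\gamma_vg)\,dg .
\end{equation}

Given $v$ and $s$, define $0\le j<q$ by $s(v_n+jt)\equiv v_n\pmod q$. Let $u_j$ be the unipotent matrix whose only non-zero off-diagonal entry is $j/q$, in position $(i,n)$. Put
\[
\gamma'=u\Big(\frac{(s-1)a}c\Big)\gamma_vu_j .
\]
The last row of $\gamma'$ is $v'=(v_1,\dots,v_r,v_n+jt)$. For $k,l\le r$, the $(k,l)$ and $(k,n)$ entries of $\gamma'-\gamma_v$ are
\[
a_k\,\frac{s-1}t\,\frac{v_l}q\qquad\text{and}\qquad a_k\,\frac{s(v_n+jt)-v_n}{qt}.
\]
Both are integers, so $\gamma'\in\Gamma$. Also $\bar\chi(v_n)\chi(s)=\bar\chi(v_n')$. The map $(v,s)\mapsto(v',j)$ is a bijection onto the pairs with $v'\in\mathcal V$, $0\le j<q$ and $v_n'\not\equiv jt\pmod q$. Thus the sum over $v$ in \eqref{avg} equals
\[
\frac1{q-1}\sum_{j=0}^{q-1}G_j(u_j^{-1}g),\qquad
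G_j(g)=\sum_{\substack{v'\in\mathcal V\\ v_n'\not\equiv jt\ (q)}}\bar\chi(v_n')\Phi(\gamma_{v'}g).
\]
Each $G_j(u(\xi)h)$ is $\Z^r$-periodic in $\xi$. Because $i\le n-2$, we have $W(u_jg)=W(g)$. So a translation in $\xi$ removes $u_j^{-1}$ from the integral. Finally, $\sum_jG_j$ counts each $v'$ exactly $q-1$ times. This proves \eqref{avg}.

\subsection{Reduction to a mean square}
Only $O((R/q)^{n-2}R)$ rows $v$ contribute to \eqref{avg}. For $g\in\mathcal C$, the vector $(\gamma_vg)^{-1}x(v)$ is the $i$-th column of $g^{-1}$, so its length is at most a constant $C_0$. For $|\det g|=1$ define
\[
H(g)=\sum_{\substack{x=\binom ac\text{ primitive}\\|g^{-1}x|\le C_0}}|\Phi^x(g)|^2 .
\]
This is a function on $\Gamma_\infty\backslash\HH$. By Cauchy--Schwarz and \eqref{fold},
\begin{equation}\label{cs}
|I_i(t)|^2\ll(R/q)^{n-2}R\int_{\Gamma_\infty\backslash\HH}H .
\end{equation}

Write $g=|\det h|^{-1/n}u(\xi)h$. On the support of $H$ we have $|\det h|\asymp R^{-n}$, by \eqref{supp}. The condition $|g^{-1}x|\le C_0$ then gives $|h^{-1}(a-c\xi)|\ll R$, that is,
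\[
\xi=a/c+h\eta\quad\text{with}\quad|\eta|\ll Y .
\]
In these variables $u(\xi)h=u(a/c)\,h\,u(\eta)$ and $d\xi\,dh/|\det h|=d\eta\,dh$. For $\beta\in\mathcal H_r$ and fixed $\eta$, put
\begin{align*}
\Psi_\beta(a,h)&=\frac{|\det h|^{-1/2}}{q-1}\sum_{s\in\mathcal S}\chi(s)\,\Phi_\beta\big(u(sa/c)\,h\,u(\eta)\big),\\
\mathcal N(\beta)^2&=\int_{\GL_r(\Z)\backslash\GL_r(\R)}c^{-r}\sumstar_{a\bmod c}|\Psi_\beta(a,h)|^2\,dh,
\end{align*}
where $a$ runs over primitive vectors modulo $c$. Unfolding the $\xi$-integral against the sum over $a\in\Z^r$, we obtain
\[
\int_{\Gamma_\infty\backslash\HH}H\ll Y^rc^rR^{-n}\sup_{|\eta|\ll Y}\mathcal N(b_z)^2=R^{-1}\sup_{|\eta|\ll Y}\mathcal N(b_z)^2 .
\]
By \eqref{cs}, Lemma \ref{A} will follow from
\begin{equation}\label{goal}
\mathcal N(b_z)\ll q^{-1/2+\epsilon}.
\end{equation}
Apply Lemma \ref{factor} with $k=r$ and $\ell=cz$. We treat $B_d$ by counting and $M_d$ by GRH.

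\subsection{The factor $B_d$}
We show that
\begin{equation}\label{NB}
\mathcal N(B_d)^2\ll dq^{-1+\epsilon}.
\end{equation}
Expand in $\xi$, with $w$ running over rows:
\[
\Phi_{B_d}(u(\xi)h)=\sum_{w\in\Z^r}\phi(w,h)e(w\xi).
\]
If $\phi(w,h)\ne0$, then $w$ is $m_r$ times a primitive vector, for some $\m$ in the support of $B_d$. Since $r\ge2$ we have $m_r\mid d$, and in particular $w\not\equiv0\pmod q$. By \eqref{supp} we also have $|wh|\asymp1$, and the lattice $\Z^rh$ has covolume $\gg1/(dN)$ and is generated by vectors of length $O(1)$. By Parseval and \eqref{unfold},
\[
\int_{\GL_r(\Z)\backslash\GL_r(\R)}\sum_w|\phi(w,h)|^2\frac{dh}{|\det h|}\ll\|B_d\|^2\ll q^\epsilon .
\]

Extend the sum in $\mathcal N(B_d)^2$ to all $a$ modulo $c$ and open the square. Orthogonality forces $sw\equiv s'w'\pmod q$. For given $w,w'$ this has at most $q-1$ solutions $(s,s')$. So
\[
c^{-r}\sum_{a\bmod c}|\Psi_{B_d}(a,h)|^2\le\frac{|\det h|^{-1}}{q-1}\sum_{w\parallel w'\ (\mathrm{mod}\ q)}|\phi(w,h)\phi(w',h)|.
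\]
Fix $w$ and apply Lemma \ref{count} to the vectors $w'h$ that occur. If they lie on a real line, there are at most two for each divisor $m_r$ of $d$. Otherwise there are $O(dN/q)$ of them. In both cases there are $O(dq^\epsilon)$, and \eqref{NB} follows.

\subsection{The factor $M_d$}
We interpret $\Psi_\beta$ adelically. Let $P\subset\GL_n$ be the group of matrices with last row $(0,\dots,0,1)$, and extend $\psi$ to the standard character of $U(\Q)\backslash U(\mathbb A)$. Let $W_{\m,p}$ be the function on $P(\Q_p)$ that is supported on $U(\Q_p)y_\m P(\Z_p)$ and satisfies $W_{\m,p}(uy_\m k)=\psi_p(u)$. It depends only on the $p$-part of $\m$. Then $\Phi_{[\m]}$ is the restriction to $P(\R)$ of
\[
\widetilde\Phi_\m(g)=\rho(\m)^{-1}\sum_{\gamma\in U(\Q)\backslash P(\Q)}\Big(W\otimes\bigotimes_pW_{\m,p}\Big)(\gamma g).
\]
Let $a_0=(0,\dots,0,1)^T\in\Z^r$. Let $\widetilde\eta\in\mathbb A^r$ have real component $\eta$ and finite component $-a_0/c$. On $\GL_r(\Q)\backslash\GL_r(\mathbb A)$ consider the function
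\begin{equation}\label{adelic}
\mathbf h\longmapsto|\det\mathbf h|^{-1/2}\,\widetilde\Phi_\m\big(\mathbf h\,u(\widetilde\eta)\big).
\end{equation}
Take $\mathbf h=hk$ with $h\in\GL_r(\R)$, $k\in\GL_r(\widehat\Z)$ and $ka_0\equiv a\pmod c$. There \eqref{adelic} equals $|\det h|^{-1/2}\Phi_{[\m]}(u(a/c)hu(\eta))$. Hence $\Psi_{[\m]}$ is an average of central translates of \eqref{adelic}, and $\mathcal N$ is a constant multiple of the $L^2$ norm on $\GL_r(\Q)\backslash\GL_r(\mathbb A)$.

The function \eqref{adelic} is a smooth, compactly supported Poincar\'e series on $\GL(r)$, formed with a generic character. So its spectrum consists of isobaric sums $\sigma$ of unitary cuspidal representations. It is invariant under all $k$ with $ka_0\equiv a_0\pmod c$. By \cite{JPSS}, applied to the contragredient, the conductor of $\sigma$ divides $c$.

Pair \eqref{adelic} with a cusp form or Eisenstein series in $\sigma$, and unfold. The result is a product of local Whittaker integrals. At $p\nmid c$ the translation by $u(\widetilde\eta)$ has no effect. Since
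\[
\rho(\m)^2=|\m|\prod_jm_j^{j(r-j)},
\]
Shintani's formula shows that the local factor at such a prime is exactly the $p$-component of $[\m](\sigma)$. The element $M_d$ involves only primes $p\nmid c$. Therefore the spectral measures $\nu_\beta$ of $\Psi_\beta$, normalized to have mass $\mathcal N(\beta)^2$, satisfy
\[
d\nu_{M_dB_d}(\sigma)=\big|\overline{M_d}(\sigma)\big|^2\,d\nu_{B_d}(\sigma).
\]
By Lemma \ref{grh},
\[
\mathcal N(M_dB_d)^2\ll q^\epsilon\int C(\sigma)^\epsilon\,d\nu_{B_d}(\sigma).
\]

Since $d$ and $|\eta|$ are at most $q^{O(1)}$, derivatives of $\Psi_{B_d}$ of bounded order trivially have norm $q^{O(1)}$. Applying generators of the centre of the enveloping algebra gives $\int C(\sigma)\,d\nu_{B_d}\ll q^{A}$ for some $A=A(n)$. So the range $C(\sigma)>q^{2A+2}$ contributes $O(q^{-1})$ to the last integral. With \eqref{NB} we conclude that
\[
\mathcal N(M_dB_d)\ll d^{1/2}q^{-1/2+\epsilon}.
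\]
There are $O(q^\epsilon)$ divisors $d$ of $\ell^n$. The triangle inequality now gives \eqref{goal}, and Lemma \ref{A} follows. \qed

\section{PROOF OF LEMMA \ref{B} -- DESCENT TO $\GL(1)$}\label{last}

Here $v=(0,\dots,0,c,v_n)$. We have $I_{n-1}(t)=\sum_\m b_z(\m)K(\m)$, where for every $\m\in\N^r$ we put
\begin{equation}\label{K}
K(\m)=\rho(\m)^{-1}\int_{\mathcal C}\overline{W(g)}\sum_\gamma\bar\chi(\gamma_{nn})W(y_\m\gamma g)\,dg .
\end{equation}
The sum runs over $\gamma\in U(\Z)\backslash\Gamma$ with last row in $\mathcal V_{n-1}(t)$. We bound $K$ in mean square, and then show that its Fourier transform in $m_1$ lives on a small set.

\subsection{The size of $K$}
Let $\beta$ be any sequence supported on $|\m|\ll R^n$. Only $O(R)$ rows $v$ contribute to $\sum\beta(\m)K(\m)$. By Cauchy--Schwarz, \eqref{fold} and \eqref{unfold}, this sum is $O(R^{1/2}\|\beta\|)$. By duality,
\begin{equation}\label{bessel}
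\sum_{|\m|\ll R^n}|K(\m)|^2\ll R .
\end{equation}

\subsection{The frequencies of $K$}
Sort the matrices $\gamma$ into double cosets $U(\Q)\varpi U(\Q)$ with $\varpi$ monomial. Say that the $j$-th column of $\varpi$ has its entry $\varpi_j$ in row $\kappa(j)$. The shape of the last row gives $\kappa(n-1)=n$ and $\varpi_{n-1}=c$. By the standard compatibility condition \cite{F}, a double coset contributes zero to \eqref{K} unless
\[
\psi(y_\m\varpi u\varpi^{-1}y_\m^{-1})=\psi(u)\qquad\text{for all }u\in U(\R)\cap\varpi^{-1}U(\R)\varpi .
\]
If $\kappa(j)<\kappa(j+1)$, we may test this on the root group in position $(j,j+1)$. We find that $\kappa(j+1)=\kappa(j)+1$ and $m_{\kappa(j)}\varpi_j=\varpi_{j+1}$. Descending induction from $j=n-2$ then gives
\[
\kappa(j)=j+1\quad(j\le n-1),\qquad\varpi_1=c_1:=\frac c{m_2\cdots m_r}.
\]
We keep only the double cosets that satisfy these relations, none of which involves $m_1$. The first column of each remaining $\gamma$ is $(a,c_1,0,\dots,0)^T$. So $c_1$ is an integer and $(a,c_1)=1$.

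Fix $m_2,\dots,m_r$. On the support of $b_z$ they are prime to $q$. Hence their product divides $t$, there are $O(q^\epsilon)$ choices, and $c_1\ge q$. The remaining variable satisfies
\[
m_1\asymp X_1:=R^n\Big/\prod_{j=2}^rm_j^j .
\]
For a non-zero term of \eqref{K}, write $\gamma g=u\operatorname{diag}(y_1,\dots,y_n)k$. Since $g$ is upper triangular, the $(1,1)$ entry of $u^{-1}\gamma g$ is $g_{11}(a-u_{12}c_1)$. It also equals $y_1k_{11}$. By \eqref{supp},
\begin{equation}\label{freq}
\Big|u_{12}-\frac a{c_1}\Big|\ll\frac{y_1}{c_1}\asymp\frac{R}{m_1c}\asymp\frac Y{X_1}.
\end{equation}

Choose a fixed $V_1\in C_c^\infty(0,\infty)$ with $V_1(m_1/X_1)=1$ on the support of $b_z$. Put $K_1(m)=V_1(m/X_1)K(m,m_2,\dots,m_r)$. By \eqref{K}, $K_1$ is a superposition, of total mass $q^{O(1)}$, of functions $V_2(m/X_1)e(mu_{12})$. Here $V_2$ lies in a bounded subset of $C_c^\infty(0,\infty)$, and $u_{12}$ satisfies \eqref{freq}. By Poisson summation, $\sum_mK_1(m)e(-m\theta)$ is $O(q^{-A})$ for every $A$ outside
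\[
\mathfrak M=\Big\{\frac a{c_1}+x:\ (a,c_1)=1,\ |x|\le\frac{q^\epsilon Y}{X_1}\Big\}\subset\R/\Z .
\]
Put $\mathbf z=(m_2,\dots,m_r,z)$ and $T(\theta)=\sum_mb_{\mathbf z}(m)e(m\theta)$. By Parseval and \eqref{bessel},
\begin{equation}\label{major}
\Big|\sum_mb_{\mathbf z}(m)K_1(m)\Big|^2\ll R\int_{\mathfrak M}|T(\theta)|^2d\theta+q^{-1}.
\end{equation}

\subsection{The integral over $\mathfrak M$}
Apply Lemma \ref{factor} with $k=1$ and $\ell=cz$. Multiplication in $\mathcal H_1$ is Dirichlet convolution, and $M_d$ is supported on integers prime to $c_1$. So $M_d$ acts on functions of $a\in(\Z/c_1\Z)^\times$ by multiplicative convolution. Its eigenvalues are M\"obius sums twisted by Dirichlet characters, and Lemma \ref{grh} bounds them. For real $\tau'$ this gives
\begin{align*}
\sumstar_{a\bmod c_1}\Big|\sum_m(M_dB_d)(m)\,m^{i\tau'}e\Big(\frac{am}{c_1}\Big)\Big|^2
&\ll\big(q(1+|\tau'|)\big)^\epsilon\sum_{a\bmod c_1}\Big|\sum_mB_d(m)\,m^{i\tau'}e\Big(\frac{am}{c_1}\Big)\Big|^2\\
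&\ll\big(q(1+|\tau'|)\big)^\epsilon(c_1+dN).
\end{align*}
We have $c_1+dN\ll q^\epsilon dc_1$.

Let $|x|\le q^\epsilon Y/X_1$. Two integrations by parts show that the Mellin transform of $y\mapsto V_1(y)e(xX_1y)$ at $i\tau'$ is $O(\min(1,(q^\epsilon Y/\tau')^2))$. So removing the factor $e(mx)$ costs $q^\epsilon Y$. Summing over $d$, we get
\[
\sumstar_{a\bmod c_1}\Big|T\Big(\frac a{c_1}+x\Big)\Big|^2\ll q^\epsilon Y^2c_1,
\qquad\text{and hence}\qquad
\int_{\mathfrak M}|T|^2\ll q^\epsilon\,\frac{Y^3c_1}{X_1}.
\]
Finally,
\[
\frac{c_1}{X_1}=\frac c{R^n}\prod_{j=2}^rm_j^{j-1}\le\frac{qt^{n-1}}{R^n}\qquad\text{and}\qquad R=qtY .
\]
So the right side of \eqref{major} is
\[
\ll q^{2-n+\epsilon}Y^{4-n}+q^{-1}\ll q^{-1+\epsilon}Y,
\]
because $n\ge3$ and $Y\gg1$. Since $Y\le R/q$, summing over $m_2,\dots,m_r$ proves Lemma \ref{B}. \qed

\end{document}
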